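\documentclass[a4paper,11pt]{article}
\usepackage{amsmath,amssymb,amsthm,booktabs}
\usepackage[margin=27mm]{geometry}

\newtheorem{theorem}{Theorem}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}

\newcommand{\R}{\mathbb{R}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\Sm}{\mathcal{S}}
\newcommand{\An}{\mathbb{A}}
\newcommand{\Hm}{\mathfrak{H}}
\newcommand{\bv}[1]{\boldsymbol{#1}}
\DeclareMathOperator{\CURL}{\bf curl}
\DeclareMathOperator{\DIV}{div}

\begin{document}

\title{An exponentially convergent method for magnetostatics on polyhedral domains based on a discrete de Rham sequence}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
In this work we prove that the mixed magnetostatic problem can be approximated with $N$ unknowns up to an error $C\exp(-bN^{1/5})$ on every Lipschitz polyhedron, for piecewise analytic permeability tensors and data. Nothing is assumed about the regularity of the solution or the topology of the domain. The method is a Galerkin scheme in a discrete de Rham sequence built on geometrically refined, anisotropic polyhedral meshes.
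The first main contribution is a weighted analytic regularity theorem, obtained by letting a group of piecewise projective maps act on the domain.
The second main contribution is the construction of cochain projections that are bounded in $L^2$ independently of the polynomial degree and of the aspect ratios of the elements.
Both hold for differential forms of any degree in any dimension $n\ge2$. They yield the rate $\exp(-bN^{1/(2n-1)})$ for Hodge--Laplace source and eigenvalue problems, including the Maxwell eigenvalue problem.
\end{abstract}

\section{Introduction}

In this work we show that the singularities of magnetic fields at edges, corners and material interfaces do not prevent a compatible discretisation from converging exponentially. The result rests on a regularity theorem and a stability theorem, both proved for the entire de Rham complex.

Let $\Omega\subset\R^3$ be a Lipschitz polyhedron with outward normal $\bv n$, and suppose for the moment that it encloses no void. As in \cite{DD21}, we look for $(\bv H,\bv A)\in\bv H(\CURL;\Omega)\times\bv H(\DIV;\Omega)$ such that
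\begin{equation}\label{eq:mag}
\begin{aligned}
\int_\Omega\mu\bv H\cdot\bv\zeta-\int_\Omega\bv A\cdot\CURL\bv\zeta&=-\int_{\partial\Omega}\bv g\cdot\bv\zeta&&\forall\bv\zeta\in\bv H(\CURL;\Omega),\\
\int_\Omega\CURL\bv H\cdot\bv v+\int_\Omega\DIV\bv A\,\DIV\bv v&=\int_\Omega\bv J\cdot\bv v&&\forall\bv v\in\bv H(\DIV;\Omega).
\end{aligned}
\end{equation}
The permeability $\mu$ is a symmetric, uniformly positive definite tensor, and $\bv g=\bv G\times\bv n$ for some $\bv G\in\bv H(\CURL;\Omega)$. We assume that $\mu$, $\bv J$ and $\bv G$ are analytic on each closed tetrahedron of some triangulation of $\Omega$. We construct spaces of degree $p$ and total dimension $N=O(p^5)$ in which the Galerkin solution satisfies
\begin{equation}\label{eq:intro}
\|\bv H-\bv H_p\|_{\bv H(\CURL;\Omega)}+\|\bv A-\bv A_p\|_{\bv H(\DIV;\Omega)}\le C\exp(-bN^{1/5}),
\end{equation}
with $b,C>0$ independent of $p$.

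Di Pietro and Droniou \cite{DD21} discretised \eqref{eq:mag} at arbitrary order on polyhedral meshes by means of the discrete de Rham (DDR) sequence, and observed optimal algebraic rates for smooth solutions. These rates were proved in \cite{DD23}. Uniform Poincar\'e inequalities are now available for general topologies and for differential forms \cite{DH23,DDHP25}, and a parallel theory exists for virtual elements \cite{DHH26}. These results concern a fixed degree and regular mesh sequences. In a polyhedron, however, the solution is in general not even in $H^1$, and material interfaces can bring its Sobolev exponent arbitrarily close to zero \cite{CD00,CDN99}. To benefit from high orders in this situation one has to raise the degree while refining towards the edges with increasingly elongated elements.

For problems that are coercive in $H^1$, this strategy goes back to Babu\v{s}ka and Guo, with whom the rates $\exp(-bN^{1/3})$ in polygons and $\exp(-bN^{1/5})$ in polyhedra originate \cite{GB86,BG96}. The analytic regularity needed in polyhedra was established by Costabel, Dauge and Nicaise \cite{CDN12} for systems with constant coefficients. Exponential convergence in axiparallel polyhedra was then proved in \cite{SSW13,SS18}.

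Less is known for Maxwell's equations. Exponential convergence is proved in polygons for nodal elements with weighted regularisation \cite{CDS05}, and is observed numerically for edge elements in polyhedra \cite{Dem08}. Edge elements have been analysed on anisotropic meshes at fixed degree, with algebraic rates \cite{BCD05}, and on a fixed mesh with increasing degree \cite{BCDDH11}. Potentials that are stable uniformly in the degree are known on tensor-product grids \cite{HL26}. We are not aware of a previous proof of an estimate such as \eqref{eq:intro} in general polyhedra, even for $\mu=1$, nor of its analogue in general polytopes of dimension $n\ge4$, even for the scalar Laplacian.

The first contribution of this work is the regularity result of Theorem \ref{thm:reg}. Multiplying the barycentric coordinates of a triangulation by positive numbers, one per vertex, defines a commutative group of bi-Lipschitz maps of $\Omega$. These maps leave the de Rham complex unchanged and modify the coefficients analytically. The solution is thus an analytic function of the group parameters, and this gives anisotropic estimates on derivatives of all orders without any study of singular exponents. Deriving regularity from analytic dependence on an artificial parameter is a known device for parabolic equations \cite{Ang90}, and the holomorphic dependence of electromagnetic fields on deformations of the domain is studied in \cite{JSZ17}. What we add is the choice of the group.

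The second contribution is Theorem \ref{thm:proj}, which provides uniformly $L^2$-bounded cochain projections on meshes whose aspect ratios grow exponentially with $p$. Its proof uses the Cohen--Macaulay property of vertex stars to decouple the sequence into copies of a sequence on a single simplex. Exponential convergence for source and eigenvalue problems (Theorems \ref{thm:main} and \ref{thm:eig}) follows from these two results and the abstract theory of \cite{AFW10}.

The paper is organised as follows. Section \ref{sec:setting} describes the continuous problem and the mesh. The discrete sequence is defined in Section \ref{sec:sequence}. Section \ref{sec:discretisation} contains the scheme, its well-posedness and the convergence theorems. The regularity theorem is proved in Section \ref{sec:reg}, and the cochain projections are built in Appendix \ref{sec:proj}. These last two parts are independent of each other, and a reader interested only in the method and its convergence can stop after Section \ref{sec:discretisation}.

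\section{Setting}\label{sec:setting}

\subsection{Differential forms and continuous problem}

From now on $n\ge2$, and $\Omega\subset\R^n$ is a bounded polytopal domain of arbitrary topology whose boundary is locally a Lipschitz graph. We fix a conforming triangulation $\Sm$ of $\Omega$. A function is \emph{piecewise analytic} if its restriction to each open $n$-simplex $S$ of $\Sm$ extends holomorphically to a complex neighbourhood of $\overline S$.

For $0\le k\le n$, let $\mu^k$ be a piecewise analytic field of symmetric, uniformly positive definite endomorphisms of $\Lambda^k\R^n$. We equip $L^2\Lambda^k$ with the product $(u,v)=\int_\Omega\mu^ku\cdot v$ and its norm $\|\cdot\|$. The space $H\Lambda^k=\{u\in L^2\Lambda^k: du\in L^2\Lambda^{k+1}\}$ has the norm $\|u\|_d=(\|u\|^2+\|du\|^2)^{1/2}$. Omitting the form degree means taking the sum over all degrees. The notation $a\lesssim b$ means $a\le Cb$ with $C$ depending only on $\Omega$, $\Sm$ and the $\mu^k$.

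We use the following classical facts \cite{AFW10,Pic84}. Forms that are smooth on $\overline\Omega$ are dense in $H\Lambda^k$. The operator $d$ has closed range. The space $\Hm^k$ of harmonic forms (closed, and orthogonal to exact forms) is finite-dimensional, and each cohomology class contains a Whitney form on $\Sm$. The intersection of the domains of $d$ and $d^*$ is compactly embedded in $L^2\Lambda^k$, so the Moore--Penrose inverse $d^\dagger:L^2\Lambda^{k+1}\to L^2\Lambda^k$ is compact.

Fix $k$. For $(\sigma,u)$ and $(\tau,v)$ in $W=H\Lambda^{k-1}\times H\Lambda^k$, set
\begin{align*}
\mathcal A((\sigma,u),(\tau,v))&=(\sigma,\tau)-(u,d\tau)+(d\sigma,v)+(du,dv),\\
\mathcal L(\tau,v)&=(f_0,\tau)-(f_1,d\tau)+(f,v),
\end{align*}
where $f_0\in L^2\Lambda^{k-1}$ and $f_1,f\in L^2\Lambda^k$. The Hodge--Laplace problem reads: Find $(\sigma,u,h)\in W\times\Hm^k$ such that
\begin{equation}\label{eq:weak}
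\mathcal A((\sigma,u),(\tau,v))+(h,v)-(u,h')=\mathcal L(\tau,v)\qquad\forall(\tau,v,h')\in W\times\Hm^k.
\end{equation}
It is well-posed \cite[Theorem 3.2]{AFW10}. Problem \eqref{eq:mag} is the case $n=3$, $k=2$, with $\mu^1=\mu$, the other $\mu^j$ equal to the identity, and $(f_0,f_1,f)=(\mu^{-1}\CURL\bv G,\bv G,\bv J)$. The multiplier $h$ accounts for voids. The cases $k=0$ and $k=n$ are the scalar Neumann and Dirichlet problems.

\subsection{Mesh}

Let $\Delta_m=\{x\in\R^m:1>x_1>\dots>x_m>0\}$. Its barycentric coordinates are $\beta_j=x_j-x_{j+1}$ for $0\le j\le m$, where $x_0=1$ and $x_{m+1}=0$. We call $\{\beta_j=0\}$ its \emph{facet $j$}. For $m\ge2$, $\Delta_m$ is a cone over $\Delta_{m-1}$:
\[
x=(t,ty),\qquad t\in(0,1),\quad y\in\Delta_{m-1}.
\]
Facet $0$ is the base $\{t=1\}$, and the other facets are the cones over those of $\Delta_{m-1}$. The Euclidean metric is equivalent to $dt^2+t^2|dy|^2$. Hence, for a $k$-form $u=u_1(t)+dt\wedge u_2(t)$,
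\begin{equation}\label{eq:cone}
\|u\|_{L^2(\Delta_m)}^2\approx\int_0^1\Big(t^{m-1-2k}\|u_1(t)\|^2_{L^2(\Delta_{m-1})}+t^{m+1-2k}\|u_2(t)\|^2_{L^2(\Delta_{m-1})}\Big)dt.
\end{equation}
Iterating the cone construction gives the Duffy coordinates $(t_1,\dots,t_n)\in(0,1)^n$ on $\Delta_n$, with $x_j=t_1\cdots t_j$.

Let $L\ge1$ be a number of layers and put $\varepsilon=2^{-L}$. The mesh of $\Delta_1$ has a single element. The mesh of $\Delta_m$ consists of the \emph{tip} $\{t<\varepsilon\}$ and of the sets $\{2^{-l}<t<2^{1-l},\ y\in T\}$, where $1\le l\le L$ and $T$ is an element of $\Delta_{m-1}$. All these elements are convex polytopes.

The $n$-simplices of the barycentric subdivision $\Sm'$ of $\Sm$ are called \emph{chambers}. A vertex of $\Sm'$ has \emph{colour} $j$ if it is the barycentre of a $j$-simplex of $\Sm$. A chamber has one vertex $a_j$ of each colour $j$, and we identify it with $\Delta_n$ through $x\mapsto a_0+\sum_jx_j(a_j-a_{j-1})$. These identifications agree on common faces. Copying the mesh of $\Delta_n$ into every chamber gives a polytopal mesh of $\Omega$ with $O(L^{n-1})$ elements.

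Given a chamber inside $S\in\Sm$, we number the barycentric coordinates of $S$ so that $\lambda_0>\dots>\lambda_n$ on that chamber. Then
\begin{equation}\label{eq:lambda}
\lambda_i=\sum_{j\ge i}\frac{\beta_j}{j+1}=t_1\cdots t_i\,m_i(t),
\end{equation}
where $m_i$ is a polynomial with $\frac1{n+1}\le m_i\le1$ on $[0,1]^n$. For $n=3$, the numbers $\lambda_1$, $\lambda_2$, $\lambda_3$ are comparable to the distances to the vertices, edges and faces of $S$, respectively.

\section{Global discrete de Rham sequence}\label{sec:sequence}

\subsection{Discrete spaces}

The \emph{trace} of a form on a hypersurface is its pull-back to it. Let $r\ge1$. On the partition of $(\varepsilon,1)$ by the points $2^{-l}$, let $Y_r$ be the complex of continuous piecewise polynomials of degree $\le r$ and of $1$-forms with piecewise polynomial coefficient of degree $\le r-1$.

We set $X_{r,L}(\Delta_1)=\mathcal P^r\oplus\mathcal P^{r-1}dt$. For $m\ge2$, a form $u$ belongs to $X_{r,L}(\Delta_m)$ if there is a constant function $c$ such that
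\begin{equation}\label{eq:space}
u\in Y_r\otimes X_{r,L}(\Delta_{m-1})\text{ on }\{t>\varepsilon\},\qquad
\operatorname{tr}_{\{t=\varepsilon\}}u=c,\qquad u=c\text{ on }\{t<\varepsilon\}.
\end{equation}
For a form of positive degree, this means that $c=0$. The global space $X_{r,L}$ consists of the forms that belong to $X_{r,L}(\Delta_n)$ on each chamber and have single-valued traces on the facets of the chambers.

These forms are smooth on each closed element and have matching traces, so $X_{r,L}\subset H\Lambda$. By induction on $m$, the spaces are stable under $d$, they increase with $r$ and with $L$, and
\begin{equation}\label{eq:product}
X^0_{1,L}\cdot X_{r,L}\subset X_{r+1,L},\qquad\dim X_{r,L}\lesssim L^{n-1}r^n.
\end{equation}
The method uses as many layers as its degree:
\[
X_p=X_{p,p},\qquad N=\dim X_p\lesssim p^{2n-1}.
\]

\begin{remark}[Comparison with finite elements]
Table \ref{tab:3d} describes the case $n=3$. The hexahedra are trilinear images of a cube and carry the usual tensor-product sequence. Their aspect ratios reach the order of $2^p$. The remaining elements carry reduced spaces, and each tip is a polyhedron whose base is divided into $p+1$ faces.
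\end{remark}

\begin{table}[ht]\centering\small
\begin{tabular}{lccccc}
\toprule
Elements & Number & $X_p^0$ & $X_p^1$ & $X_p^2$ & $X_p^3$\\
\midrule
Tips at the vertices & $O(1)$ & $\R$ & $0$ & $0$ & $0$\\
Prisms along the edges & $O(p)$ & $\mathcal P^p(t_1)$ & $\mathcal P^{p-1}(t_1)\,dt_1$ & $0$ & $0$\\
Hexahedra & $O(p^2)$ & $\mathcal Q^p$ & N\'ed\'elec & Raviart--Thomas & $\mathcal Q^{p-1}$\\
\bottomrule
\end{tabular}
\caption{Local spaces in dimension three.}\label{tab:3d}
\end{table}

\subsection{Interpolator}

On an interval, let $I_p$ be the Lagrange interpolator at the $p+1$ Gauss--Lobatto points, extended to $1$-forms by $I_p\,dv=dI_pv$. By \cite[Section 13]{BM97}, $\|I_pv\|_{L^2}\lesssim\|v\|_{L^2}$ for polynomials of degree $\le4p$, and $\|(I_pv)'\|_{L^2}\lesssim\|v'\|_{L^2}$ for all $v\in H^1$.

Taking tensor products in \eqref{eq:space}, and leaving the constant on the tip unchanged, defines $I_p$ on each chamber. It commutes with $d$. It also commutes with traces on facets, because the endpoints are interpolation nodes. The weights in \eqref{eq:cone} vary by a bounded factor on each interval. We thus obtain a cochain projection
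\begin{equation}\label{eq:Ip}
I_p:X_{4p,L}\to X_{p,L}\quad\text{with}\quad\|I_pv\|\lesssim\|v\|.
\end{equation}

\subsection{Cochain projections and exactness}

\begin{theorem}[Uniformly bounded cochain projections]\label{thm:proj}
There is $p_0$ such that, for all $p\ge p_0$ and all $k$, there is a projection $\pi_p$ of $L^2\Lambda^k$ onto $X_p^k$ satisfying
\[
\|\pi_pu\|\lesssim\|u\|\quad\forall u\in L^2\Lambda^k,\qquad d\pi_pu=\pi_pdu\quad\forall u\in H\Lambda^k.
\]
Moreover, $\pi_pu\to u$ for all $u\in L^2\Lambda^k$, and the inclusion $X_p\subset H\Lambda$ induces an isomorphism in cohomology.
\end{theorem}

\begin{proof}
See Appendix \ref{sec:proj}.
\end{proof}

\section{Discretisation}\label{sec:discretisation}

\subsection{Discrete problem}

Let $W_p=X_p^{k-1}\times X_p^k$, and let $\Hm_p^k$ be the space of closed forms in $X_p^k$ that are orthogonal to $dX_p^{k-1}$. The scheme reads: Find $(\sigma_p,u_p,h_p)\in W_p\times\Hm_p^k$ such that
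\begin{equation}\label{eq:discrete}
\mathcal A((\sigma_p,u_p),(\tau,v))+(h_p,v)-(u_p,h')=\mathcal L(\tau,v)\qquad\forall(\tau,v,h')\in W_p\times\Hm_p^k.
\end{equation}

\subsection{Well-posedness analysis}

\begin{corollary}[Uniform stability]\label{cor:stab}
Let $p\ge p_0$. Then:
\begin{enumerate}
\item[(i)] $\|v\|\lesssim\|dv\|$ for every $v\in X_p^k$ orthogonal to the closed forms of $X_p^k$;
\item[(ii)] the bilinear form in \eqref{eq:discrete} satisfies an inf--sup condition for the norm $\|\tau\|_d+\|v\|_d+\|h'\|$, with a constant independent of $p$;
\item[(iii)] the gap between $\Hm^k$ and $\Hm_p^k$ is at most $e_p=\sup\{\|h-\pi_ph\|:h\in\Hm^k,\ \|h\|\le1\}$.
\end{enumerate}
\end{corollary}

\begin{proof}
These statements hold for every family of subcomplexes of a closed Hilbert complex that admits uniformly bounded cochain projections \cite[Theorems 3.5, 3.6 and 3.8]{AFW10}. Theorem \ref{thm:proj} supplies the projections.
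\end{proof}

\subsection{Convergence rate}

Let $\mathcal V$ be the set of vertices of $\Sm$, and let $x_V$ and $\lambda_V$ be the position and the hat function of $V\in\mathcal V$. For $s\in\R^{\mathcal V}$, define
\begin{equation}\label{eq:Phi}
\Phi_s(x)=\frac{\sum_Ve^{s_V}\lambda_V(x)\,x_V}{\sum_Ve^{s_V}\lambda_V(x)}.
\end{equation}
We have $\Phi_0=\mathrm{id}$ and $\Phi_s\circ\Phi_{s'}=\Phi_{s+s'}$. Each $\Phi_s$ is an orientation-preserving bi-Lipschitz homeomorphism of $\overline\Omega$ that maps every simplex of $\Sm$ onto itself.

Given a chamber inside $S$, we use $\xi=(\lambda_1,\dots,\lambda_n)$ as affine coordinates on $S$ and set
\[
D_\delta(\xi)=\big\{z\in\C^n:\ |z_i-\xi_i|<\delta\xi_i\ \text{ for }i<n,\quad|z_n-\xi_n|<\delta\xi_{n-1}\big\}.
\]
The last radius involves $\xi_{n-1}$, so this polydisc may cross the facet $\{\lambda_n=0\}$ of $S$.

\begin{definition}[Weighted analytic forms]
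The space $\An$ consists of the forms $u\in L^2\Lambda$ with the following properties.
\begin{enumerate}
\item[(A1)] The map $s\mapsto\Phi_s^*u$ extends to a holomorphic $L^2\Lambda$-valued map near $0\in\C^{\mathcal V}$.
\item[(A2)] There are $\delta,M,C>0$ such that, for every point $\xi$ of every chamber, the Cartesian components of $u$ on $S\cap D_\delta(\xi)$ extend holomorphically to $D_\delta(\xi)$, with modulus at most $C\xi_{n-1}^{-M}$.
\item[(A3)] $u\in L^q\Lambda$ for some $q>2$.
\end{enumerate}
\end{definition}

Piecewise analytic forms belong to $\An$. By Cauchy's inequalities, (A2) gives
\[
|\partial_\xi^\alpha u|\le C^{|\alpha|+1}\alpha!\;\xi_1^{-\alpha_1}\cdots\xi_{n-2}^{-\alpha_{n-2}}\,\xi_{n-1}^{-\alpha_{n-1}-\alpha_n-M}\qquad\forall\alpha\in\mathbb N^n.
\]
For $n=3$, a derivative along an edge costs the inverse distance to the vertex, and a transverse derivative costs the inverse distance to the edge, as in the classes of \cite{CDN12}.

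\begin{theorem}[Analytic regularity]\label{thm:reg}
Let $\nu\in\R$, let $f_0,f_1$ be piecewise analytic, and let $f\in\An$. If $(\sigma,u)\in W$ satisfies
\begin{equation}\label{eq:nu}
\mathcal A((\sigma,u),(\tau,v))-\nu(u,v)=\mathcal L(\tau,v)\qquad\forall(\tau,v)\in W,
\end{equation}
then $\sigma$, $d\sigma$, $u$ and $du$ belong to $\An$.
\end{theorem}

\begin{proof}
See Section \ref{sec:reg}.
\end{proof}

Since $\pi_p$ is bounded in $L^2$ and commutes with $d$, we only need approximation in $L^2$. In this norm the singularities can simply be cut off.

\begin{lemma}[Approximation]\label{lem:approx}
For every $u\in\An\cap H\Lambda^k$ there are $b,C>0$ such that $\inf_{v\in X_p^k}\|u-v\|\le Ce^{-bp}$ for all $p\ge1$. In particular, $\bigcup_pX_p^k$ is dense in $L^2\Lambda^k$.
\end{lemma}

\begin{proof}
Let $\eta=2^{-l}$ with $1\le l\le p$. Let $\chi$ be equal to $0$ on $[0,\eta]$, to $1$ on $[2\eta,1]$, and affine in between. On each chamber put $u_\eta=\chi(t_1)\cdots\chi(t_{n-1})\,u$. The set where $u_\eta\ne u$ has measure $\lesssim\eta$, so (A3) and H\"older's inequality give $\|u-u_\eta\|\le C\eta^{1/2-1/q}$.

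The form $u_\eta$ is supported on elements that are boxes in the coordinates $t$, with $t_j\ge\eta$ for all $j<n$. Let $t$ lie in such a box, and let $t'\in\C^n$ satisfy $|t_j'-t_j|<\delta't_j$ for $j<n$ and $|t_n'-t_n|<\delta'$. By \eqref{eq:lambda}, $\xi(t')\in D_\delta(\xi(t))$ if $\delta'$ is small enough in terms of $\delta$ and $n$. Also, $\xi_{n-1}\gtrsim\eta^{n-1}$. Rescale the box to the unit cube. By (A2), the coefficients of $u_\eta$ in the rescaled coordinates are holomorphic on a fixed complex neighbourhood of the closed cube, and bounded there by $C\eta^{-(n-1)M}$.

By Bernstein's theorem, these coefficients are approximated uniformly, at a fixed geometric rate, by polynomials of degree $\le p-1$ in each variable. The tensor-product interpolator $I_p$ reproduces such polynomials, and its maximum norm grows at most polynomially in $p$. Returning to Cartesian components costs a fixed power of $\eta^{-1}$. Hence
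\[
\|u_\eta-I_pu_\eta\|\le C\eta^{-M'}e^{-b_0p},
\]
with $C,M',b_0>0$ independent of $\eta$ and $p$.

The form $u$ belongs to $H\Lambda^k$ and is smooth on the closed boxes under consideration, so $u_\eta$ has single-valued traces. The same is then true of $I_pu_\eta$. This form vanishes where some $t_j<\eta$ with $j<n$, and has zero trace on $\{t_j=\eta\}$. Thus $I_pu_\eta\in X_p^k$. Taking $l=\lceil cp\rceil$ with $c>0$ small proves the estimate. Density follows because polynomial forms belong to $\An\cap H\Lambda^k$.
\end{proof}

\begin{theorem}[Exponential convergence]\label{thm:main}
Let $f_0,f_1$ be piecewise analytic and let $f\in\An$. There are $b,C>0$ such that, for all $p\ge p_0$, the solutions of \eqref{eq:weak} and \eqref{eq:discrete} satisfy
\[
\|\sigma-\sigma_p\|_d+\|u-u_p\|_d+\|h-h_p\|\le C\exp\big(-bN^{1/(2n-1)}\big).
\]
\end{theorem}

\begin{proof}
If $h'\in\Hm^k$, then $(0,h')$ solves \eqref{eq:nu} with $\nu=0$ and zero data. Hence $\Hm^k\subset\An$. Applying Theorem \ref{thm:reg} with $f-h$ in place of $f$, we find that $\sigma,d\sigma,u,du\in\An\cap H\Lambda$. For any $w\in\An\cap H\Lambda$, Theorem \ref{thm:proj} and Lemma \ref{lem:approx} give
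\[
\|w-\pi_pw\|\lesssim\inf_{v\in X_p}\|w-v\|\le Ce^{-bp}.
\]
Since $\pi_p$ commutes with $d$ and $\Hm^k$ is finite-dimensional,
\begin{equation}\label{eq:interp}
\|\sigma-\pi_p\sigma\|_d+\|u-\pi_pu\|_d+e_p\le Ce^{-bp}.
\end{equation}

The exact solution satisfies \eqref{eq:discrete} up to the residual $-(u,h')$, $h'\in\Hm_p^k$. As $u\perp\Hm^k$, Corollary \ref{cor:stab}(iii) bounds this residual by $e_p\|u\|\|h'\|$. It also provides $\hat h\in\Hm_p^k$ with $\|h-\hat h\|\le e_p\|h\|$. Apply the inf--sup condition to $(\sigma_p-\pi_p\sigma,u_p-\pi_pu,h_p-\hat h)$. With \eqref{eq:interp} and the triangle inequality, this bounds the error by $Ce^{-bp}$. Finally, $N\lesssim p^{2n-1}$.
\end{proof}

We next consider the eigenvalue problem: Find $u\in H\Lambda^k\setminus\{0\}$ and $\nu>0$ such that
\begin{equation}\label{eq:eig}
(du,dv)=\nu(u,v)\qquad\forall v\in H\Lambda^k,
\end{equation}
where $k<n$. For $n=3$ and $k=1$, it describes the resonances of a perfectly conducting cavity with permeability $\mu^1$ and permittivity $(\mu^2)^{-1}$. Let $\nu_1\le\nu_2\le\cdots$ be its eigenvalues, and let $\nu_{1,p}\le\nu_{2,p}\le\cdots$ be all the positive eigenvalues of its Galerkin discretisation in $X_p^k$, both counted with multiplicity.

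\begin{theorem}[Exponential convergence without spurious modes]\label{thm:eig}
For every $j$ there are $b,C>0$ such that, for $p$ large enough,
\[
|\nu_j-\nu_{j,p}|\le C\exp\big(-bN^{1/(2n-1)}\big).
\]
The same bound holds for the $L^2$-gap between the eigenspace of $\nu_j$ and the sum of the discrete eigenspaces of the $\nu_{i,p}$ with $\nu_i=\nu_j$.
\end{theorem}

\begin{proof}
Let $d_p^\dagger:L^2\Lambda^{k+1}\to X_p^k$ be the Moore--Penrose inverse of $d|_{X_p^k}$. The numbers $\nu_j^{-1}$ and $\nu_{j,p}^{-1}$ are the nonzero eigenvalues of the compact self-adjoint operators $\mathcal T=d^\dagger(d^\dagger)^*$ and $\mathcal T_p=d_p^\dagger(d_p^\dagger)^*$.

If $g\in dX_p^k$, then $d_p^\dagger g-\pi_pd^\dagger g$ is a closed discrete form, hence orthogonal to $d^\dagger g-d_p^\dagger g$. Thus $\|d^\dagger g-d_p^\dagger g\|\le\|(1-\pi_p)d^\dagger g\|$. If $g\perp dX_p^k$, then $d_p^\dagger g=0$, and $(d^\dagger g,v)=(g,(1-\pi_p)(d^\dagger)^*v)$ for all $v$ because $(d^\dagger)^*v$ is exact. Therefore
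\[
\|d^\dagger-d_p^\dagger\|\le\|(1-\pi_p)d^\dagger\|+\|(1-\pi_p)(d^\dagger)^*\|\to0,
\]
since $d^\dagger$ is compact and $\pi_p\to1$ strongly. So $\mathcal T_p\to\mathcal T$ in norm. By \cite{Osb75}, the eigenvalues then converge with their multiplicities, and both errors in the statement are at most $C\|(\mathcal T-\mathcal T_p)|_{\mathcal E}\|$, where $\mathcal E$ is the eigenspace of $\nu_j$.

Any $u\in\mathcal E$ is orthogonal to all closed forms. Hence $(0,u)$ solves \eqref{eq:nu} with $\nu=\nu_j$ and zero data, so $u\in\An$. For the same reason, $(0,\mathcal Tu,0)$ and $(0,\mathcal T_pu,0)$ solve \eqref{eq:weak} and \eqref{eq:discrete} with data $(0,0,u)$. Theorem \ref{thm:main}, applied to a basis of $\mathcal E$, concludes the proof.
\end{proof}

\begin{remark}[Curved domains]
Pull-back by a bi-Lipschitz, piecewise analytic map preserves the form of \eqref{eq:weak} and the piecewise analyticity of coefficients and data. Theorems \ref{thm:main} and \ref{thm:eig} therefore hold, with the transported spaces, on every image of $\Omega$ under such a map. This allows curved faces and interfaces, and edges of variable opening.
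\end{remark}

\begin{remark}[Scope]
The sequence $X_p$ is conforming, and integrals are assumed to be exact. We do not prove the same estimate for the fully discrete products of \cite{DD21}. The constants $b$, $C$ and $p_0$ are not explicit. The exponent $1/(2n-1)$ is the classical one for $n=2,3$, and we do not claim that it is optimal.
\end{remark}

\section{Analytic regularity}\label{sec:reg}

In this section we prove Theorem \ref{thm:reg}, one property at a time. Constants may depend on the solution and the data.

\subsection{Dependence on the group parameters}

We prove (A1). For real $s$, the pull-back $\Phi_s^*$ is an automorphism of $H\Lambda$ that commutes with $d$. On $j$-forms, write $\Phi_s^*v=J_s\,(v\circ\Phi_s)$, where $J_s$ is the $j$th exterior power of $D\Phi_s^{\mathsf T}$. A change of variables gives
\[
(v,w)=\int_\Omega\mu_s^j\,\Phi_s^*v\cdot\Phi_s^*w,\qquad
\mu_s^j=\det(D\Phi_s)\,J_s^{-\mathsf T}(\mu^j\circ\Phi_s)J_s^{-1}.
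\]
On each closed simplex, \eqref{eq:Phi} is analytic in $(s,x)$ and $\Phi_0=\mathrm{id}$. Hence $J_s^{\pm1}$ and $\mu_s^j$ extend to holomorphic $L^\infty$-valued functions of $s$ near $0$. The same holds for $\Phi_s^*\psi$ when $\psi$ is piecewise analytic.

Complexify the spaces and extend the forms bilinearly. Let $B_s:W\to W'$ be the operator of the left-hand side of \eqref{eq:nu} with coefficients $\mu_s^j$. Let $\mathcal L_s$ be the right-hand side with these coefficients and the pulled-back data. Both are holomorphic near $s=0$. For real $s$, the pair $U_s=(\Phi_s^*\sigma,\Phi_s^*u)$ satisfies
\begin{equation}\label{eq:Bs}
B_sU_s=\mathcal L_s.
\end{equation}

We claim that $B_0$ is Fredholm. Let $\hat B$ be the operator obtained for $s=0$ and $\nu=-1$. Testing $\hat B(\tau,v)$ with $(\tau,v)$ and $(0,d\tau)$ gives an inf--sup condition, and the form is symmetric after a change of sign of the first test component. So $\hat B$ is an isomorphism. With $\iota(\tau,v)=v\in L^2\Lambda^k$ and $\iota'$ its transpose,
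\[
B_0=\hat B\big(1-(\nu+1)\hat B^{-1}\iota'\iota\big).
\]
The operator $\iota\hat B^{-1}\iota'$ maps $L^2\Lambda^k$ boundedly into the intersection of the domains of $d$ and $d^*$, so it is compact. Thus $(\hat B^{-1}\iota'\iota)^2$ is compact, and the claim follows.

An element of $\ker B_0$ is determined by its second component. We can therefore choose finitely many polynomial $(n-k)$-forms $\psi_i$ such that $\ell(\tau,v)=(\int_\Omega v\wedge\psi_i)_i$ is injective on $\ker B_0$. The operator $(B_0,\ell)$ is injective with closed range, so it has a bounded left inverse $G$. For real $s$,
\[
\ell(U_s)=\Big(\int_\Omega u\wedge\Phi_{-s}^*\psi_i\Big)_i=:c_s,
\]
and $c_s$ extends holomorphically near $0$. With \eqref{eq:Bs}, we obtain for small real $s$
\[
U_s=\big[G\circ(B_s,\ell)\big]^{-1}G(\mathcal L_s,c_s).
\]
The right-hand side is a holomorphic $W$-valued function near $0$. This proves (A1) for $\sigma$, $d\sigma$, $u$ and $du$.

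\subsection{Holomorphic extension}

We prove (A2). Fix a chamber inside $S$, and identify $u$ with the vector of its Cartesian components.

\medskip\noindent\textbf{1. Extension inside the simplex.}
The functions $y_i=\log(\lambda_i/\lambda_0)$, $1\le i\le n$, map $S$ diffeomorphically onto $\R^n$. In these coordinates the maps $\Phi_s$ are the translations. By (A1), $u\circ\Phi_s=J_s^{-1}\Phi_s^*u$ is holomorphic in $s$ with values in $L^2(S)$. Cauchy's inequalities give, for the distributional derivatives,
\[
\|\partial_y^\alpha u\|_{L^2(S)}\le C^{|\alpha|+1}\alpha!\qquad\forall\alpha\in\mathbb N^n.
\]
Lebesgue measure on $S$ is a constant multiple of $\lambda_0\cdots\lambda_n\,dy$, and each $\lambda_i$ varies by a bounded factor on a unit cube in $y$. Sobolev's inequality on such cubes yields
\[
|\partial_y^\alpha u|\le C^{|\alpha|+1}\alpha!\,(\lambda_0\cdots\lambda_n)^{-1/2}.
\]
Thus $u$ is real analytic in $S$, and its Taylor series in $y$ converge on polydiscs of a fixed radius.

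Let $\xi\in S$ satisfy $\xi_1\ge\dots\ge\xi_n$ and $\lambda_0(\xi)\ge1/(2n+2)$. If $|z_i-\xi_i|<\delta\xi_i$ for all $i$, then $|y(z)-y(\xi)|\lesssim\delta$. For $\delta$ small, independently of $\xi$, it follows that
\begin{equation}\label{eq:inner}
u\text{ extends holomorphically to }\{|z_i-\xi_i|<\delta\xi_i,\ 1\le i\le n\},\text{ with }|u|\le C\xi_n^{-n/2}.
\end{equation}

\medskip\noindent\textbf{2. The equation.}
It remains to enlarge the last radius from $\delta\xi_n$ to a multiple of $\xi_{n-1}$. Let $d^*$ now denote the formal adjoint of $d$ in $S$ for the weighted products. Test forms supported in $S$ give
\begin{equation}\label{eq:strong}
\sigma=d^*(u-f_1)+f_0,\qquad(dd^*+d^*d-\nu)u=f-df_0+dd^*f_1.
\end{equation}
The coefficient of $\partial_{\xi_n}^2u$ in the second equation is $-(ee^*+e^*e)$, where $e=d\lambda_n\wedge{}$ and $e^*$ is its pointwise weighted adjoint. Since $\ker e=\operatorname{im}e$, this matrix is invertible on $\overline S$, hence on a complex neighbourhood of $\overline S$.

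We use the linear Cauchy--Kovalevskaya theorem in the following form; see, e.g., \cite[Section 17]{Tre75}. Given $\delta,A>0$, there are $\delta_1\in(0,\delta)$ and $C>0$ with this property. Suppose that the matrices $a_\alpha$ are holomorphic and bounded by $A$ on $\{|w|_\infty<\delta\}$, and that $F,g_0,g_1$ are bounded and holomorphic on the polydiscs of radius $\delta$. Then
\begin{equation}\label{eq:CK}
\partial_{w_n}^2v=\sum_{|\alpha|\le2,\ \alpha_n\le1}a_\alpha\partial_w^\alpha v+F,\qquad v|_{w_n=0}=g_0,\quad\partial_{w_n}v|_{w_n=0}=g_1
\end{equation}
has a holomorphic solution on $\{|w|_\infty<\delta_1\}$, unique as a germ at $0$, and $|v|\le C(\sup|F|+\sup|g_0|+\sup|g_1|)$. What matters here is that $\delta_1$ does not depend on the size of $F$, $g_0$, $g_1$.

\medskip\noindent\textbf{3. Extension across the facet.}
Let $\xi$ lie in the chamber, and let $0<\theta<\delta\le1/2$. Introduce $w$ by
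\[
z_i=\xi_i(1+w_i)\quad(i<n),\qquad z_n=\xi_{n-1}(\theta+w_n).
\]
Suppose first that $\xi_n<\theta\xi_{n-1}$. Then $\{|w|_\infty<\delta\}\subset D_{2\delta}(\xi)$. Multiply the second equation in \eqref{eq:strong} by $\xi_{n-1}^2$ and solve for $\partial_{w_n}^2u$. This gives an equation of the form \eqref{eq:CK}, in which each derivative $\partial_{w_i}$, $i<n$, comes with a factor $\xi_{n-1}/\xi_i\le1$. For $\delta$ small, the $a_\alpha$ are therefore holomorphic and bounded by a constant $A$ independent of $\xi$ and $\theta$. Since $f\in\An$, we can also arrange that $F$ is holomorphic with $|F|\le C\xi_{n-1}^{-M}$. This determines $\delta_1$, and we now fix $\theta=\delta_1/2$.

The point $w=0$ is $\xi^*=(\xi_1,\dots,\xi_{n-1},\theta\xi_{n-1})$. We have $\lambda_0(\xi^*)\ge(1-\theta)\lambda_0(\xi)\ge1/(2n+2)$, so \eqref{eq:inner} applies at $\xi^*$. It shows that $u$ and $\partial_{w_n}u$ are holomorphic on $\{w_n=0,\ |w|_\infty<\delta\}$ and bounded there by $C\xi_{n-1}^{-n/2}$. The solution $v$ of \eqref{eq:CK} with these Cauchy data equals $u$ near $\xi^*$. By real analyticity, it equals $u$ on the convex set $S\cap\{|w|_\infty<\delta_1\}$. Since $D_\theta(\xi)\subset\{|w|_\infty<\delta_1\}$, (A2) holds at $\xi$.

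If instead $\xi_n\ge\theta\xi_{n-1}$, then \eqref{eq:inner} gives the required extension to $D_{\theta\delta}(\xi)$ directly. This proves (A2) for $u$. It follows for $du$, $\sigma$ and $d\sigma$ from \eqref{eq:strong} and Cauchy's inequalities, after halving the radii and increasing $M$.

\subsection{Higher integrability}

Property (A3) is an estimate of Meyers type \cite{Mey63}. We derive it with the skew-adjoint operator of Kerzman and Stein \cite{KS78}.

\begin{lemma}[Higher integrability]\label{lem:meyers}
Let $w\in H\Lambda^j$ satisfy $(w,d\tau)=(g_0,\tau)+(g_1,d\tau)$ for all $\tau\in H\Lambda^{j-1}$, where $g_0\in L^2$ and $g_1\in L^{q_1}$ with $q_1>2$. Then $w\in L^q$ for some $q>2$.
\end{lemma}

\begin{proof}
By \cite[Theorem 4.6 and Remark 4.12]{CM10}, there are operators $R$ and $K$ on forms over $\Omega$ such that $dR+Rd=1-K$, where $R$ is bounded from $L^q$ to $W^{1,q}$ for $1<q<\infty$, and $K$ takes values in $C^\infty(\overline\Omega)$. The operator $P=dR$ and its weighted adjoint $P^*$ are bounded on all these $L^q$.

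Decrease $q_1$ so that $H^1\subset L^{q_1}$ and $W^{1,q_1'}\subset L^2$. Then $w-Pw=R\,dw+Kw\in L^{q_1}$. Taking $\tau=R\varphi$ in the hypothesis gives $P^*w=R^*g_0+P^*g_1\in L^{q_1}$. Hence $(1+\Theta)w\in L^{q_1}$, where $\Theta=P^*-P$.

As $\Theta$ is skew-adjoint, $\|1-\theta(1+\Theta)\|^2\le(1-\theta)^2+\theta^2\|\Theta\|^2<1$ on $L^2$ for small $\theta>0$. By the Riesz--Thorin theorem, used with the pointwise norm defined by $\mu^j$, this operator also has norm $<1$ on $L^q$ for some $q\in(2,q_1)$. The Neumann series for $(1+\Theta)^{-1}$ thus converges on both $L^2$ and $L^q$, and $w\in L^q$.
\end{proof}

Equation \eqref{eq:nu} implies, for all test forms of the appropriate degrees,
\begin{align*}
(u,d\tau)&=(\sigma-f_0,\tau)+(f_1,d\tau),&(du,dv)&=(f+\nu u-d\sigma,v),\\
(\sigma,d\rho)&=(f_0,d\rho),&(d\sigma,d\tau)&=(f+\nu u,d\tau).
\end{align*}
Lemma \ref{lem:meyers} applies in turn to $u$, $du$, $\sigma$ and $d\sigma$. This proves (A3) and completes the proof of Theorem \ref{thm:reg}.\qed

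\appendix

\section{Construction of the cochain projections (Theorem \ref{thm:proj})}\label{sec:proj}

We work successively on an interval, on the reference simplex, on a vertex star and on $\Omega$. The local operators reproduce the discrete forms of degree $r$ but take values in those of degree $2r$. The degree is lowered at the end by \eqref{eq:Ip}. Hidden constants depend neither on $r$ nor on $L$, and norms on reference domains are the unweighted $L^2$-norms.

\subsection{Operators in one dimension}

\begin{lemma}\label{lem:1d}
Consider a partition of an interval in which adjacent lengths differ by a factor at most $2$, and impose a homogeneous Dirichlet condition at any of its two endpoints (possibly none). For $r\ge1$ there are linear operators $P^0,P^1$ on $L^2$ such that:
\begin{enumerate}
\item[(i)] $P^0$ maps into the continuous piecewise polynomials of degree $\le2r$ that satisfy the Dirichlet conditions, and fixes those of degree $\le r$;
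\item[(ii)] $P^1$ maps into the piecewise polynomials of degree $\le2r-1$, and fixes those of degree $\le r-1$;
\item[(iii)] $(P^0v)'=P^1v'$ for all $v\in H^1$ satisfying the Dirichlet conditions;
\item[(iv)] the $L^2$-norm of $P^0v$ or $P^1v$ on a subinterval is $\lesssim$ that of $v$ on this subinterval and its neighbours.
\end{enumerate}
\end{lemma}

\begin{proof}
On $(-1,1)$, let $\mathsf L_j$ be the Legendre polynomials and $\Pi_l$ the $L^2$-projector onto $\mathcal P^l$. Consider the de la Vall\'ee Poussin mean $V=\frac1r\sum_{l=r}^{2r-1}\Pi_l$. It fixes $\mathcal P^r$, and satisfies $\|Vv\|\le\|v\|$ and $|Vv(\pm1)|\lesssim r\|v\|$.

For $v\in H^1$ write $v'=\sum_j(2j+1)\gamma_j\mathsf L_j$, so that $\|v'\|^2=\sum_j2(2j+1)\gamma_j^2$. From $(2j+1)\mathsf L_j=\mathsf L_{j+1}'-\mathsf L_{j-1}'$ we get
\[
v-\Pi_lv=\gamma_l\mathsf L_{l+1}+\gamma_{l+1}\mathsf L_l+\sum_{j>l}\gamma_j(\mathsf L_{j+1}-\mathsf L_{j-1}).
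\]
The last sum vanishes at $\pm1$, and its derivative is $v'-\Pi_lv'$. Moreover, $\|\mathsf L_l'\|^2=l(l+1)$, and $\sum_{l=r}^{2r}|\gamma_l|\lesssim\|v'\|$ by the Cauchy--Schwarz inequality. Averaging over $l$ gives
\[
\|(Vv)'\|\lesssim\|v'\|,\qquad|(Vv-v)(\pm1)|\lesssim r^{-1}\|v'\|.
\]
The polynomial $\psi=(1+x)\mathsf L_r'/(r(r+1))$ equals $1$ at $1$ and $0$ at $-1$. It satisfies $\|\psi\|\lesssim r^{-1}$ and, by Markov's inequality in $L^2$, $\|\psi'\|\lesssim r$.

Transport $V$ and $\psi$ to each subinterval $I$. This gives $V_I$ and, for each endpoint $a$ of $I$, a polynomial $\psi_{I,a}$ equal to $1$ at $a$ and $0$ at the other endpoint. For each non-Dirichlet node $a$, choose an adjacent subinterval $I(a)$. On $I$ define
\begin{align*}
P^0v&=V_Iv+\sum_{a\in\partial I}\big[V_{I(a)}v(a)-V_Iv(a)\big]\psi_{I,a},\\
P^1g&=(V_IG)'+\sum_{a\in\partial I}\big[(V_{I(a)}G-G)(a)-(V_IG-G)(a)\big]\psi_{I,a}'.
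\end{align*}
Here $G$ is any primitive of $g$, and the first term in each bracket is omitted if $a$ is a Dirichlet node. The result does not depend on the choice of $G$. Properties (i)--(iii) are read from these formulas, and (iv) follows from the bounds above by scaling.
\end{proof}

\subsection{Operators on the reference simplex}

For $D\subset\{0,\dots,m\}$, let $H_D\Lambda(\Delta_m)$ be the space of forms whose extension by zero to $\{\beta_j>0\ \forall j\notin D\}$ belongs to $H\Lambda$ on that set. For a piecewise smooth form in $H\Lambda(\Delta_m)$, this means that its traces on the facets $j\in D$ vanish. Set $X_{r,L,D}=X_{r,L}(\Delta_m)\cap H_D\Lambda(\Delta_m)$.

\begin{lemma}\label{lem:simplex}
For $1\le m\le n$, every $D$, and all $r,L\ge1$, there is an operator $\pi_D:L^2\Lambda(\Delta_m)\to X_{2r,L,D}$ that preserves the form degree, fixes $X_{r,L,D}$, commutes with $d$ on $H_D\Lambda(\Delta_m)$, and satisfies $\|\pi_Du\|\lesssim\|u\|$.
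\end{lemma}

\begin{proof}
The case $m=1$ is Lemma \ref{lem:1d}. Let $m\ge2$ and $D'=D\setminus\{0\}$. We identify $D'$ with a set of facets of $\Delta_{m-1}$, and let $\pi'$ be the corresponding operator given by the induction hypothesis.

\medskip\noindent\textbf{1. A homotopy on the tip.}
Since $0\notin D'$, there is a ball $B$ whose closure lies in the set where $\beta_j<0$ for $j\in D'$ and $\beta_j>0$ for $j\notin D'$. The convex hull $U$ of $B$ and $\Delta_m$ lies in $\{\beta_j>0\ \forall j\notin D'\}$. Let $K$ be the regularised Poincar\'e operator on $U$ \cite[Section 3]{CM10}, that is, the average of the cone homotopies centred at the points of $B$, with a smooth weight of integral one. It is bounded from $L^2$ to $H^1$, it vanishes on $0$-forms, and
\[
dKu+K\,du=u-Mu.
\]
Here $Mu$ is the weighted mean over $B$ if $u$ is a $0$-form, and $Mu=0$ in positive degree.

Apply $K$ to forms on $\Delta_m$ extended by zero. For $j\in D'$, the half-space $\{\beta_j<0\}$ is convex and contains $B$, so $Ku$ vanishes on it. Hence $Ku\in H_{D'}\Lambda(\Delta_m)$. Also, $Mu=0$ if $D'\ne\emptyset$. Scaling by $\varepsilon$, we obtain operators $K,M$ on the tip $\varepsilon\Delta_m$ with the same properties and
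\[
\|Ku\|\lesssim\varepsilon\|u\|,\qquad|Mu|\lesssim\varepsilon^{-m/2}\|u\|.
\]

\medskip\noindent\textbf{2. Making the form constant on the tip.}
Let $\chi(t)$ be equal to $1$ for $t\le\varepsilon$, to $0$ for $t\ge2\varepsilon$, and affine in between. Let $\varrho$ be the identity on the tip, and the folding $(t,y)\mapsto((3\varepsilon-t)/2,y)$ on $\{\varepsilon<t<2\varepsilon\}$. The map $\varrho$ is continuous, bi-Lipschitz on each of the two pieces uniformly in $\varepsilon$, and preserves the lateral facets. So $w\mapsto\chi\varrho^*w$ maps $H_{D'}\Lambda(\varepsilon\Delta_m)$ into $H_D\Lambda(\Delta_m)$. For $u\in H_D\Lambda(\Delta_m)$, set
\[
Zu=u-d(\chi\varrho^*Ku)-\chi\varrho^*K\,du.
\]
Then $Zu\in H_D\Lambda(\Delta_m)$ and $dZu=Z\,du$. The homotopy identity gives
\begin{equation}\label{eq:Z}
Zu=\chi Mu+u_0,\qquad u_0=u-\chi\varrho^*u-d\chi\wedge\varrho^*Ku.
\end{equation}
The right-hand side is defined for all $u\in L^2$, and $\|\chi Mu\|+\|u_0\|\lesssim\|u\|$. The form $u_0$ vanishes on the tip. If $u\in X_{r,L,D}$ equals $c$ on the tip, then $Ku=0$, $Mu=c$ and $u_0=u-c\chi$.

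\medskip\noindent\textbf{3. Tensor product.}
Let $P=(P^0,P^1)$ be given by Lemma \ref{lem:1d} on the geometric partition of $(\varepsilon,1)$. We impose a Dirichlet condition at $\varepsilon$, and also at $1$ if $0\in D$. Define
\[
\pi_Du=\chi Mu+(P\otimes\pi')u_0,
\]
where the last term is extended by zero to the tip. This form belongs to $X_{2r,L,D}$, and it equals $u$ if $u\in X_{r,L,D}$. By Lemma \ref{lem:1d}(iv), $P$ is uniformly bounded for the weights in \eqref{eq:cone}. Hence $\|\pi_Du\|\lesssim\|u\|$.

It remains to check commutation. Let $u\in H_D\Lambda(\Delta_m)$. On $(\varepsilon,1)\times\Delta_{m-1}$, the form $u_0$ satisfies the Dirichlet conditions of both factors. Extend it in $t$, by zero across a Dirichlet end and by reflection across a free end, then dilate slightly and mollify in $t$. This approximates $u_0$ in the graph norm by forms $u_1(t)+dt\wedge u_2(t)$, where $u_1,u_2$ are smooth in $t$ with values in $H_{D'}\Lambda(\Delta_{m-1})$ and $u_1$ vanishes at the Dirichlet ends. The operator $P\otimes\pi'$ commutes with $d$ on such forms, hence on $u_0$.

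Finally, \eqref{eq:Z} and $dZu=Z\,du$ give $du_0=(du)_0-(Mu)\,d\chi$. If $Mu\ne0$, then $D'=\emptyset$, so $\pi'1=1$ and $P\otimes\pi'$ fixes $d\chi$. In all cases, therefore, $d\pi_Du=(P\otimes\pi')(du)_0=\pi_Ddu$.
\end{proof}

\subsection{Decoupling on vertex stars}

Let $a$ be a vertex of $\Sm'$ and $\Gamma_a$ the set of chambers containing it. For each colour $j$, let $A_j\subset\R^{\Gamma_a}$ be the space of vectors that take equal values on chambers sharing their facet $j$. The next lemma is a standard consequence of the theory of face rings; see \cite{Gar80}, and \cite{Dav87} for the resulting decomposition in the case of reflection groups.

\begin{lemma}\label{lem:basis}
There are a basis $(e_l)_l$ of $\R^{\Gamma_a}$ and sets $D_l\subset\{0,\dots,n\}$ such that $A_j=\operatorname{span}\{e_l:j\notin D_l\}$ for every $j$.
\end{lemma}

\begin{proof}
Let $\Sigma$ be the closed star of $a$. The link in $\Sigma$ of a face containing $a$ is its link in a triangulation of the manifold $\overline\Omega$. It thus has the homology of a point or of a sphere of its own dimension. The link of any other face, including the empty one, is a cone. By Reisner's criterion \cite[Corollary II.4.2]{Sta96}, the face ring $\R[\Sigma]$ is Cohen--Macaulay.

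Grade this ring by $\mathbb N^{n+1}$ according to the colours, and let $\vartheta_j$ be the sum of the variables of colour $j$. The $\vartheta_j$ form a homogeneous system of parameters \cite[Section III.4]{Sta96}. So $\R[\Sigma]$ is a free $\R[\vartheta_0,\dots,\vartheta_n]$-module with a multihomogeneous basis. Keep those basis elements $\eta_l$ whose multidegree is the indicator of a set $D_l$, and put $e_l=\eta_l\prod_{j\notin D_l}\vartheta_j$.

By freeness, the $e_l$ are a basis of the component of multidegree $(1,\dots,1)$, which is $\R^{\Gamma_a}$. Those with $j\notin D_l$ span the multiples of $\vartheta_j$ in this component. Multiplication by $\vartheta_j$ sends the monomial of a facet without colour $j$ to the sum of the chambers containing it. These multiples therefore form $A_j$.
\end{proof}

Regard a form $w$ on the star as a vector $(w_\gamma)_{\gamma\in\Gamma_a}$ of forms on $\Delta_n$, and expand it as $w=\sum_le_l\,w_l$. Let $j_a$ be the colour of $a$, and put $\hat D_l=D_l\cup\{j_a\}$. Suppose that each $w_\gamma$ is piecewise smooth and belongs to $H\Lambda(\Delta_n)$. By Lemma \ref{lem:basis}, $w$ has single-valued traces and zero trace on the facets opposite to $a$ if and only if $w_l\in H_{\hat D_l}\Lambda(\Delta_n)$ for all $l$.

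We define $\pi_aw=\sum_le_l\,\pi_{\hat D_l}w_l$, extended by zero outside the star. The change of basis is independent of $r$ and $L$. By Lemma \ref{lem:simplex}, $\pi_a$ is uniformly bounded from $L^2$ into $X_{2r,L}$. It commutes with $d$ on the forms $w$ just described, and fixes those that belong to $X_{r,L}$.

\subsection{Proof of Theorem \ref{thm:proj}}

\noindent\textbf{1. A partition of unity and cohomology representatives.}
Define $\Psi_1=\mathrm{id}$ on $\Delta_1$, and
\[
\Psi_m(t,ty)=\max(0,2t-1)\,\big(1,\Psi_{m-1}(y)\big)\quad\text{on }\Delta_m.
\]
Each $\Psi_m$ is Lipschitz and piecewise smooth, and maps every closed face of $\Delta_m$ into itself. Applying $\Psi_n$ on each chamber thus gives a Lipschitz map $\Psi$ of $\overline\Omega$. By induction on $m$ in \eqref{eq:space}, $\Psi^*$ maps continuous piecewise affine functions on $\Sm'$ into $X^0_{1,1}$. In the same way, it maps Whitney forms into $X_{r_0,1}$ for some $r_0$ depending only on $n$.

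Let $\phi_a$ be the pull-back by $\Psi$ of the hat function of the vertex $a$ of $\Sm'$. Then $\phi_a\in X^0_{1,1}$, $\sum_a\phi_a=1$, and $\phi_a$ vanishes outside the star of $a$ and on the facets opposite to $a$.

The straight homotopy from $\mathrm{id}$ to $\Psi$ is piecewise smooth and preserves all closed simplices of $\Sm'$. So $\Psi^*\omega$ is cohomologous to $\omega$ for every closed Whitney form $\omega$. Given an orthonormal basis $(h_i)$ of $\Hm$, we can therefore write $h_i=\omega_i+d\zeta_i$, with closed $\omega_i\in X_{r_0,1}$ and $\zeta_i\in H\Lambda$. The operator $\mathcal Ru=d^\dagger u+\sum_i(u,h_i)\zeta_i$ is compact on $L^2\Lambda$ and takes values in $H\Lambda$. By the Hodge decomposition,
\begin{equation}\label{eq:R}
d\mathcal Ru+\mathcal R\,du=u-\sum_i(u,h_i)\,\omega_i\qquad\forall u\in H\Lambda.
\end{equation}

\medskip\noindent\textbf{2. A projection with bounded commutator.}
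Let $p\ge r_0$, and take $L=p$ and $r=p+1$, so that $2r\le4p$. Define $Q_p,E_p:L^2\Lambda\to X_p$ by
\[
Q_pu=I_p\sum_a\pi_a(\phi_au),\qquad E_pu=I_p\sum_a\pi_a(d\phi_a\wedge u).
\]
Both are bounded uniformly in $p$, by \eqref{eq:Ip} and the bounds on $\pi_a$. For $u$ smooth on $\overline\Omega$, and then by density for $u\in H\Lambda$,
\begin{equation}\label{eq:comm}
dQ_pu=Q_pdu+E_pu.
\end{equation}
Applying $d$ to \eqref{eq:comm}, and using \eqref{eq:comm} for $du$, gives $dE_pu=-E_pdu$.

If $u\in X_p$, then $\phi_au\in X_{p+1,p}$ by \eqref{eq:product}. Hence $Q_pu=u$, and \eqref{eq:comm} gives $E_pu=0$. The spaces $X_p$ are nested and have dense union by Lemma \ref{lem:approx}. It follows that $E_p\to0$ strongly. As $\mathcal R$ is compact, $\|E_p\mathcal R\|\to0$.

\medskip\noindent\textbf{3. Conclusion.}
Set $\tilde\pi_p=Q_p+E_p\mathcal R$. For $u\in H\Lambda$, using \eqref{eq:comm}, \eqref{eq:R} and $E_p\omega_i=0$,
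\[
d\tilde\pi_pu=Q_pdu+E_p(u-d\mathcal Ru)=Q_pdu+E_p\mathcal R\,du=\tilde\pi_pdu.
\]
Choose $p_0\ge r_0$ such that $\|E_p\mathcal R\|\le1/2$ for all $p\ge p_0$. The restriction of $\tilde\pi_p$ to $X_p$ is $1+E_p\mathcal R$, so it has an inverse of norm at most $2$, which commutes with $d$. Following the device of Sch\"oberl used in \cite{CW08}, we set
\[
\pi_p=(\tilde\pi_p|_{X_p})^{-1}\tilde\pi_p.
\]
This is a uniformly $L^2$-bounded cochain projection onto $X_p$. It converges strongly to the identity because the $X_p$ are nested with dense union. The map induced in cohomology by $X_p\subset H\Lambda$ is injective because $\pi_p$ is a left inverse of the inclusion. It is surjective because $X_p$ contains the forms $\omega_i$.\qed

\end{document}
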